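\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definitio}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bs}{\mathsf{s}}
\newcommand{\ii}{\mathsf{i}}\newcommand{\dd}{\mathsf{d}}
\newcommand{\trop}{\mathrm{trop}}
\newcommand{\Exch}{\mathbb{E}\mathrm{xch}}
\newcommand{\edge}{v \overset{k}{\text{---}} v'}
\DeclareMathOperator{\Span}{span}
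\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\sgn}{sgn}

\title[The Tits alternative for cluster modular groups]{Intersection numbers and the Tits alternative for cluster modular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The subgroups of a mapping class group are controlled by intersection numbers and train tracks. In this paper, we carry a part of this theory over to arbitrary cluster modular groups, with the $F$-invariant in the role of the intersection number. We prove that every subgroup of a cluster modular group is amenable or contains a free group of rank two. When the mutation class has a reddening sequence, we prove the full Tits alternative.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

W. P. Thurston studied the mapping class group of a surface through its action on measured foliations. Two tools make this action tractable. The \emph{intersection number} detects whether two foliations cross. A \emph{train track} gives a cone of foliations on which the action can be written by integral matrices. Building on this theory, J. McCarthy \cite{McC} and N. Ivanov \cite{Iva} proved that mapping class groups satisfy the \emph{Tits alternative}: as for linear groups \cite{Tits}, each subgroup is virtually solvable or contains a free group of rank two.

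V. Fock and A. Goncharov \cite{FG} attach to a mutation class $\bs$ of seeds a discrete group $\Gamma_\bs$, the \emph{cluster modular group}. Its elements, the \emph{mutation loops}, act on the tropical variety $\cX_\bs(\bR^\trop)$ by piecewise-linear maps. For the class of a punctured surface, $\Gamma_\bs$ is the mapping class group up to finite index. For most other classes, no description of $\Gamma_\bs$ is known, and one would like to know how much of Thurston's theory survives.

T. Ishibashi proposed a Nielsen--Thurston classification of mutation loops \cite{Ish19}, and has recently studied fixed points of finite subgroups \cite{Ish26}. Ishibashi and S. Kano introduced \emph{sign stability} as a counterpart of the pseudo-Anosov property \cite{IK}. For punctured surfaces, Kano \cite{Kan} translated train tracks into domains of linearity, and used invariant tracks to show that every pseudo-Anosov class has a sign-stable power. He also asked how this picture extends to the outside of the $g$-vector fan and to other mutation classes. These works treat cyclic or finite subgroups.

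This paper has two goals. The first is to find a substitute for an invariant train track for a whole subgroup, in an arbitrary mutation class (Part \ref{part:free}). The second is to deduce the Tits alternative from it (Part \ref{part:Tits}). Throughout, $\bs$ is a skew-symmetric mutation class of rank $N$. We call a group \emph{small} if it contains no free subgroup of rank two.

\subsection{Invariant compatible sets and free subgroups (Part \ref{part:free})}
We place the cluster variables in $\bR^{2N}$ by their $g$- and $f$-vectors, and let $\cL_\bs$ be the closure of the union of the rays through them. The $F$-invariant extends to a continuous function $\ii$ on $\cL_\bs\times\cL_\bs$. A subset of $\cL_\bs$ is \emph{compatible} if $\ii$ vanishes on all pairs of its points. Along any mutation path, the points of a compatible set never have opposite signs, so they behave like foliations carried by a common track.

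\begin{thm}[Corollary \ref{cor:track}]\label{intro:track}
Every infinite small subgroup of $\Gamma_\bs$ has a finite index subgroup which preserves a nonzero compatible subset of $\cL_\bs$ and acts on it by integral matrices.
\end{thm}

An induction on the dimension of such sets gives our first main result. It requires no assumption on $\bs$.

\begin{thm}[Theorem \ref{thm:amenable}]\label{intro:amenable}
Every subgroup of $\Gamma_\bs$ is amenable or contains a free group of rank two.
\end{thm}

\subsection{The Tits alternative (Part \ref{part:Tits})}
When all theta functions are Laurent polynomials, the intersection number is defined on the whole of $\cX_\bs(\bR^\trop)$, including the outside of the $g$-vector fan. This lets us pass to the orthogonal of the fixed points of a subgroup, which replaces the operation of cutting a surface along a reducing system.

\begin{thm}[Theorem \ref{thm:Tits}]\label{intro:Tits}
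Assume that $\bs$ has a reddening sequence or, more generally, that its theta functions are Laurent polynomials. Then every subgroup of $\Gamma_\bs$ is virtually solvable or contains a free group of rank two.
\end{thm}

The subgroup need not be finitely generated. Reddening sequences exist for acyclic quivers, for Grassmannians, for double Bruhat and Bott--Samelson cells, and for the moduli spaces of $PGL_n$-local systems on almost all marked surfaces; see \cite{DK,GS,SW}. To our knowledge, the alternative was previously available only where $\Gamma_\bs$ had been identified with a known group.

\begin{rmk}
Several ingredients are borrowed. The intersection number of cluster variables is the $F$-invariant of P. Cao \cite{Cao}, which agrees with the $E$-invariant of \cite{DWZ}. Cao also showed that its vanishing forces sign coherence; we use a quantitative form of this fact. Choosing a limit map of minimal rank is a classical device for linear groups (see \cite{AMS}), and the use of Zariski connectedness goes back to \cite{Tits}. The polyhedrality argument in Section \ref{sec:theta} is that of Thurston \cite{Th}. The Tits alternative is also known for the plane Cremona group \cite{Can,Ure}, whereas $\Gamma_\bs$ acts birationally in dimension $N$.
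\end{rmk}

\subsection{Future directions and problems}
We do not prove Theorem \ref{intro:Tits} for every mutation class. The missing case is that of the \emph{slow} subgroups of Section \ref{sec:amenable}, for which we obtain only subexponential growth in general.

\begin{quest}
Is every slow subgroup of a cluster modular group virtually nilpotent?
\end{quest}

Solvable subgroups of mapping class groups are virtually abelian \cite{BLM}. Our argument bounds the Hirsch length, but does not give this conclusion.

\begin{quest}
In Theorem \ref{intro:Tits}, can ``solvable'' be replaced by ``abelian''?
\end{quest}

\subsection*{Organization of the paper}
In Section \ref{sec:cone}, we construct $\cL_\bs$ and isolate its properties in the notion of an intersection cone. Section \ref{sec:free} contains the ping-pong argument for an arbitrary intersection cone, and Section \ref{sec:amenable} applies it to $\cL_\bs$. In Section \ref{sec:theta}, we extend the intersection number to all tropical points, and in Section \ref{sec:Tits} we prove the Tits alternative. The cluster-theoretic results that we quote are stated in Appendix \ref{sec:app}.

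\part{Invariant compatible sets and free subgroups}\label{part:free}

In this part, we show that a subgroup either acts linearly on a compatible set, up to finite index, or contains a free group.

\section{Intersection cones}\label{sec:cone}

In this section, we construct the cone $\cL_\bs$. We write $[t]_+=\max\{t,0\}$, and $\|\cdot\|$ is the $\ell^1$-norm. We fix a base vertex $v_0\in\Exch_\bs$. When an edge $\edge$ is under discussion, we omit the superscript $(v)$ and write a prime for $(v')$.

\subsection{The $F$-invariant}
For a cluster variable $u$, let $P_u^{(v)}$ be the Newton polytope of $F_u^{(v)}$. For $w\in\cX_\bs(\bR^\trop)$, put
\[
h_u^{(v)}(w):=\max\{\langle n,w^{(v)}\rangle \mid n\in P_u^{(v)}\}.
\]
This is nonnegative because $0\in P_u^{(v)}$. For two cluster variables, define
\begin{equation}\label{eq:pairing}
\ii(u_1,u_2):=h^{(v)}_{u_1}(g(u_2))+h^{(v)}_{u_2}(g(u_1)).
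\end{equation}
The invariance in the next lemma is due to Cao \cite{Cao}. We include the short proof because we reuse it in Section \ref{sec:theta}.

\begin{lem}\label{lem:F}
The number $\ii(u_1,u_2)$ does not depend on $v$. For all $v$ and $k$, we have $\ii(u,A_k^{(v)})=f_k^{(v)}(u)$ and
\begin{equation}\label{eq:sign}
-g_k^{(v)}(u_1)\,g_k^{(v)}(u_2)\le \ii(u_1,u_2).
\end{equation}
\end{lem}

\begin{proof}
Since $F$-polynomials have nonnegative coefficients, we can take the max-plus tropicalization of \eqref{eq:Fmut}. With $g=g(u)$, it reads
\begin{equation}\label{eq:hmut}
h'_u(w)=h_u(w)+[g_k]_+[-w_k]_+-[-g_k]_+[w_k]_+ .
\end{equation}
The correction term is antisymmetric in $g$ and $w$, so it cancels in \eqref{eq:pairing}. The variable $A_k^{(v)}$ has $g=e_k$ and $F=1$ at $v$, which gives the formula for $\ii(u,A_k^{(v)})$. If $g_k(u_1)<0<g_k(u_2)$, then \eqref{eq:hmut} gives
\[
0\le h'_{u_1}(g(u_2))=h_{u_1}(g(u_2))+g_k(u_1)g_k(u_2).
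\]
By symmetry, \eqref{eq:sign} follows.
\end{proof}

Put $\check g^{(v)}:=g^{(v)}+B^{(v)}f^{(v)}$. The recursion below is a form of the initial-seed mutation of $f$-vectors (\emph{cf.} \cite{FuGy}).

\begin{lem}\label{lem:f}
The inequality \eqref{eq:sign} also holds with $\check g$ in place of $g$. For an edge $\edge$ and any cluster variable, $f'_j=f_j$ for $j\ne k$, and
\begin{equation}\label{eq:fmut}
f'_k=-f_k+\sum_j[b_{jk}]_+f_j+[-g_k]_++[\check g_k]_+ .
\end{equation}
\end{lem}

\begin{proof}
Replace every exchange matrix by its negative. By Theorem \ref{thm:gF}(3), the $g$-vector becomes $\check g$, the polytope $P$ becomes $f-P$, and $f$ is unchanged. By Lemma \ref{lem:F} the pairing is determined by the $f$-vectors, so it is unchanged too. This proves the first claim. For $j\ne k$, we have $f'_j(u)=\ii(u,A_j)=f_j(u)$.

If $w$ is a tropical point for $B$, then $-w$ is one for $-B$. The support function of $f-P$ at $-w$ is $h(w)-\langle f,w\rangle$. Take $w^{(v)}=e_k$, so that $w'=-e_k+\sum_j[b_{jk}]_+e_j$. Applying \eqref{eq:hmut} for $B$ and for $-B$, we get
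\[
h'(w)=h(w)-[-g_k]_+,\qquad h'(w)-\langle f',w'\rangle=h(w)-f_k+[\check g_k]_+ .
\]
The difference of these equalities is \eqref{eq:fmut}.
\end{proof}

\subsection{Intersection cones and compatible sets}

\begin{defi}\label{def:cone}
An \emph{intersection cone} for a group $H$ consists of
\begin{itemize}
\item a closed subset $\cL\subset\bR^d$ stable under rescaling by $\bR_{\ge0}$;
\item an action of $H$ on $\cL$ by homeomorphisms commuting with rescaling;
\item a continuous, symmetric, $H$-invariant function $\ii:\cL\times\cL\to\bR_{\ge0}$, homogeneous of degree one in each variable.
\end{itemize}
We write $\ii(X,Y)=0$ if $\ii$ vanishes on $X\times Y$, and call $K\subset\cL$ \emph{compatible} if $\ii(K,K)=0$. We require:
\begin{enumerate}
\item[(C1)] if $\ii(a,\cL)=0$, then $a=0$;
\item[(C2)] on each compatible set, each element of $H$ coincides with a linear map given by an integral matrix.
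\end{enumerate}
\end{defi}

Let $\cL^{(v)}\subset\bR^{2N}$ be the closure of the set of nonnegative multiples of the vectors $(g^{(v)}(u),f^{(v)}(u))$, where $u$ runs over the cluster variables. The rules \eqref{eq:gmut} and \eqref{eq:fmut} give homeomorphisms $\cL^{(v)}\to\cL^{(v')}$. Their composite along a closed path is the identity, since it is so on a dense subset. Thus the $\cL^{(v)}$ are the charts of a single space $\cL_\bs$, on which $\Gamma_\bs$ acts. We identify $\cL_\bs$ with $\cL^{(v_0)}$.

\begin{prop}\label{prop:L}
The pairing $\ii$ extends to $\cL_\bs$ and makes it an intersection cone for $\Gamma_\bs$.
\end{prop}

\begin{proof}
We work at $v_0$. Let $\widehat\cL$ be the closure of the set of nonnegative multiples of the triples $(g(u),f(u),P_u)$, where compact convex sets carry the Hausdorff metric. Since $P_u\subset\prod_j[0,f_j(u)]$, Blaschke's selection theorem shows that the projection $\widehat\cL\to\cL_\bs$ is proper and surjective. The formula \eqref{eq:pairing} defines a continuous function on $\widehat\cL\times\widehat\cL$. If $\hat a$ lies over $a$, then $\ii(\hat a,A_k^{(v)})=f_k^{(v)}(a)$ by continuity. By density, $\ii(\hat a,\cdot)$ depends only on $a$. So $\ii$ descends to a continuous function on $\cL_\bs\times\cL_\bs$. Invariance and the inequalities \eqref{eq:sign} for $g$ and $\check g$ pass to the closure.

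Suppose that $\ii(a,\cL_\bs)=0$. Then $f(a)=0$. The variables $A_k$ and $A'_k$ have $g_k=1$ and $g_k=-1$, so $g_k(a)=0$ by \eqref{eq:sign}. This proves (C1). On a compatible set, none of the functions $g_k^{(v)}$, $\check g_k^{(v)}$ takes two opposite signs. Hence each change of chart along a path is integral linear on that set, which proves (C2).
\end{proof}

\begin{rmk}
For a punctured surface, the entries of $f$-vectors are intersection numbers of tagged arcs \cite{Yur}. So $\ii$ extends the usual intersection number.
\end{rmk}

\begin{lem}\label{lem:linear}
Let $\cL\subset\bR^d$ be an intersection cone for $H$, and let $K$ be an $H$-invariant compatible set.
\begin{enumerate}
\item If $H$ fixes $K$ pointwise, $a\in\Span K$ and $K\cup\{a\}$ is compatible, then $H$ fixes $a$.
\item If $H$ is small, then the group of permutations of $K$ induced by $H$ is virtually polycyclic of Hirsch length at most $d^2$.
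\end{enumerate}
\end{lem}

\begin{proof}
(1): Apply (C2) to $K\cup\{a\}$.

(2): Let $V$ be the smallest rational subspace containing $K$. Two integral matrices that agree on $K$ agree on $V$, and an integral matrix that preserves $K$ maps $V$ into itself. So the induced group embeds in $GL(V\cap\bZ^d)$. It is small, hence virtually solvable by \cite{Tits}, hence virtually polycyclic by Mal'cev's theorem \cite{Seg}. Its Hirsch length is at most the dimension of the symmetric space $GL_d(\bR)/O(d)$.
\end{proof}

\section{Limit maps and free subgroups}\label{sec:free}

In this section, $\cL\subset\bR^d$ is a nonzero intersection cone for a group $H$, and $S:=\{a\in\cL\mid\|a\|=1\}$. Limits of sequences are taken along a fixed nonprincipal ultrafilter.

\subsection{Limit pairs}
Define a continuous pseudometric on $\cL$ by
\[
\dd(a,a'):=\max_{b\in S}|\ii(a,b)-\ii(a',b)|,\qquad |a|:=\dd(a,0).
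\]
By (C1) and compactness, $|a|$ and $\|a\|$ are comparable. For $\phi\in H$, put $\|\phi\|:=\max_{a\in S}\|\phi a\|$. This quantity is submultiplicative. It is comparable to $\max_{a,b\in S}\ii(\phi a,b)$, and $\ii(\phi a,b)=\ii(a,\phi^{-1}b)$. Hence there is a constant $c_0$ with
\begin{equation}\label{eq:Lip}
\|\phi^{-1}\|\le c_0\|\phi\|,\qquad \dd(\phi a,\phi a')\le\|\phi^{-1}\|\,\dd(a,a').
\end{equation}

\begin{defi}
A pair $(T,T^*)$ of maps $\cL\to\cL$ commuting with rescaling is a \emph{limit pair} if
\begin{enumerate}
\item[(L1)] on each compatible set, $T$ and $T^*$ coincide with linear maps;
\item[(L2)] there are $\phi_n\in H$ and $r_n\to\infty$ such that, uniformly in $a\in S$,
\[
\dd(r_n^{-1}\phi_na,\,Ta)\to0,\qquad \dd(r_n^{-1}\phi_n^{-1}a,\,T^*a)\to0 .
\]
\end{enumerate}
\end{defi}

\begin{lem}\label{lem:limit}
\begin{enumerate}
\item Let $(T,T^*)$ be a limit pair. Then $(T^*,T)$ is a limit pair, $\ii(Ta,b)=\ii(a,T^*b)$, the image $T(\cL)$ is compatible, and $T$ is Lipschitz for $\dd$.
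\item If $(T,T^*)$ and $(U,U^*)$ are limit pairs and $\kappa\in H$, then $(T\kappa U,\,U^*\kappa^{-1}T^*)$ is a limit pair.
\item If $r_n:=\|\phi_n\|\to\infty$, then $Ta:=\lim r_n^{-1}\phi_na$ and $T^*a:=\lim r_n^{-1}\phi_n^{-1}a$ form a limit pair with $T\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1): The first claim is clear. By (L2), $T$ and $T^*$ are bounded on $S$, and $\|\phi_n^{\pm1}\|=O(r_n)$. The adjunction formula is the limit of $\ii(\phi_na,b)=\ii(a,\phi_n^{-1}b)$, and it implies that $T$ is Lipschitz. Moreover, $\ii(Ta,Tb)=\lim r_n^{-2}\,\ii(a,b)=0$.

(2): The maps $T$, $U$, their partners and $\kappa^{\pm1}$ are linear on compatible sets and send compatible sets to compatible sets. This gives (L1). Let $(\psi_n,s_n)$ be the sequence for $U$. By \eqref{eq:Lip}, the maps $r_n^{-1}\phi_n^{\pm1}$ and $s_n^{-1}\psi_n^{\pm1}$ are uniformly Lipschitz. So (L2) holds for $(\phi_n\kappa\psi_n,\,r_ns_n)$.

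(3): A pointwise limit of linear maps is linear, so (L1) follows from (C2). The maps $r_n^{-1}\phi_n^{\pm1}$ are uniformly Lipschitz for $\dd$, and $S$ is totally bounded for $\dd$. So the pointwise convergence is uniform. As $\max_{a\in S}|r_n^{-1}\phi_na|$ is bounded away from zero, $T\neq0$.
\end{proof}

By (C1) and the adjunction formula, every limit pair satisfies, for $Y\subset\cL$,
\begin{equation}\label{eq:kernel}
T\text{ vanishes on }Y\iff \ii(Y,T^*(\cL))=0 .
\end{equation}
In particular, $T\ne0$ if and only if $T^*\ne0$.

\subsection{The ping-pong argument}
The next theorem is the main tool in both parts of the paper.

\begin{thm}\label{thm:key}
Assume that $H$ is small, and let $(T,T^*)$ be a limit pair with $T\ne0$. Then there are a finite index subgroup $H_0\subset H$ and a nonzero point $a\in T(\cL)\cup T^*(\cL)$ such that the orbit $H_0a$ is compatible.
\end{thm}

\begin{proof}
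Call a limit pair \emph{admissible} if it is nonzero and both of its images lie in $T(\cL)\cup T^*(\cL)$. The admissible pairs are stable under exchanging the two entries, and under the products of Lemma \ref{lem:limit}(2) when these are nonzero. Choose an admissible pair $(U,U^*)$ such that $C:=U(\cL)$ spans a subspace $E$ of the smallest possible dimension. Let $(W,W^*)$ be admissible and $\kappa\in H$. Then $W\kappa|_C$ extends to a linear map on $E$, whose image is the span of $W\kappa U(\cL)$. By minimality,
\begin{equation}\label{eq:dichotomy}
\text{the linear extension of $W\kappa|_C$ to $E$ is zero or injective.}
\end{equation}

If $U\eta U^*=0$ for all $\eta\in H$, then $H\cdot U^*(\cL)$ is compatible by \eqref{eq:kernel}, and we are done. Otherwise, fix $\eta$ such that the pair
\[
V_+:=U\eta U^*,\qquad V_-:=U\eta^{-1}U^*
\]
is nonzero. It is admissible and both images lie in $C$, so each of them spans $E$. Say that $\kappa\in H$ \emph{crosses} if $\ii$ does not vanish on $\kappa C\times C$. This holds for $\kappa$ if and only if it holds for $\kappa^{-1}$. We shall find a finite index subgroup $H_0$ none of whose elements crosses. Then $H_0C$ is compatible, which proves the theorem.

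\emph{Step 1: if $\kappa$ crosses, then $V_\pm\kappa$ is injective on $E$.}
Otherwise $V_\pm\kappa$ vanishes on $C$ by \eqref{eq:dichotomy}. Then $\ii(\kappa C,V_\mp(\cL))=0$, so $U^*\kappa^{-1}$ vanishes on $V_\mp(\cL)$ by \eqref{eq:kernel}. This map is linear on $C$, and $V_\mp(\cL)\subset C$ spans $E$. Hence it vanishes on $C$, that is, $\ii(\kappa^{-1}C,C)=0$. This is a contradiction.

\emph{Step 2: there are no $\kappa_1,\dots,\kappa_4\in H$ such that $\kappa_i^{-1}\kappa_j$ crosses for all $i\ne j$.}
Suppose that there are, and let $\kappa$ range over the finitely many elements $\kappa_i^{-1}\kappa_j$ with $i\ne j$. By Step 1, there are constants $c>0$ and $L\ge1$ such that $|V_\pm\kappa y|\ge c|y|$ for $y\in C$, and such that all $\kappa$ and $V_\pm\kappa$ are $L$-Lipschitz. Choose $0<\delta<1$ with $c(1-\delta)-L\delta\ge c/2$, and put
\[
\cN:=\{x\in\cL\setminus\{0\}\mid \dd(x,y)\le\delta|x|\text{ for some }y\in C\}.
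\]
Then $|V_\pm\kappa x|\ge c|x|/2$ for $x\in\cN$. By (L2) for $(V_+,V_-)$, there are $\psi\in H$ and $s>4L/c$ such that
\[
\dd(s^{-1}\psi^{\pm1}\kappa x,\,V_\pm\kappa x)\le c\delta|x|/4\qquad(x\in\cL).
\]
Since $V_\pm\kappa x\in C$, we obtain
\begin{equation}\label{eq:pingpong}
x\in\cN\ \Longrightarrow\ \psi^{\pm1}\kappa x\in\cN\ \text{ and }\ |\psi^{\pm1}\kappa x|\ge cs|x|/4>L|x| .
\end{equation}
Put $\psi_i:=\kappa_i\psi\kappa_i^{-1}$. Consider a product $\omega=\psi_{i_1}^{\pm1}\cdots\psi_{i_m}^{\pm1}$ with $m\geq1$ and no two consecutive indices equal. Take $j\ne i_m$ and $0\ne x\in C$. Applying \eqref{eq:pingpong} $m$ times gives $|\kappa_{i_1}^{-1}\omega\kappa_jx|>L|x|$, whereas $|\kappa_{i_1}^{-1}\kappa_jx|\le L|x|$. So $\omega\ne1$. Every nonempty reduced word in $\psi_1\psi_2$ and $\psi_3\psi_4$ is such a product. These two elements therefore generate a free group of rank two, contrary to the assumption.

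\emph{Step 3: a finite-dimensional representation.}
For $x\in\cL$, define a function $\Psi(x):H\to\bR^d$ by $\Psi(x)(\kappa):=U^*\kappa x$. The map $\Psi$ intertwines the action on $\cL$ with right translation of functions. It is linear on each compatible set, so it sends such a set into a subspace of dimension at most $d$.

We claim that $M:=\Span\Psi(HC)$ is finite-dimensional. If not, choose an infinite sequence $x_i\in\kappa_iC$ with the $\Psi(x_i)$ linearly independent. By Ramsey's theorem and Step 2, there are $d+1$ indices such that $\kappa_i^{-1}\kappa_j$ crosses for no two of them. The corresponding points $x_i$ form a compatible set, a contradiction.

\emph{Step 4: conclusion.}
Let $\varrho:H\to GL(M)$ be the resulting representation. Let $G$ be the identity component of the Zariski closure of $\varrho(H)$, and put $H_0:=\varrho^{-1}(G)$. By \eqref{eq:kernel}, $\kappa$ crosses if and only if $(\varrho(\kappa)\Psi(x))(1)\ne0$ for some $x\in C$. So there is a Zariski open subset $O\subset G$ such that $\kappa\in H_0$ crosses exactly when $\varrho(\kappa)\in O$. The group $G$ is irreducible and $\varrho(H_0)$ is dense in it. If $O$ were nonempty, we could choose $\kappa_1,\dots,\kappa_4\in H_0$ successively with $\varrho(\kappa_j)\in\bigcap_{i<j}\varrho(\kappa_i)O$. This contradicts Step 2. Hence no element of $H_0$ crosses.
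\end{proof}

\section{Amenability of small subgroups}\label{sec:amenable}

In this section, we apply Theorem \ref{thm:key} to $\cL_\bs$. By Theorem \ref{thm:gF}(4), a mutation loop $\phi$ is determined by the $N$ integral vectors $g^{(v_0)}(\phi A_j^{(v_0)})$. Therefore
\begin{equation}\label{eq:count}
\#\{\phi\in\Gamma_\bs\mid\|\phi\|\le R\}=O(R^{N^2})\qquad(R\to\infty).
\end{equation}

\begin{cor}\label{cor:track}
If $H\subset\Gamma_\bs$ is infinite and small, then a finite index subgroup of $H$ preserves a nonzero compatible subset of $\cL_\bs$ and acts on it by integral matrices.
\end{cor}

\begin{proof}
By \eqref{eq:count}, $\|\cdot\|$ is unbounded on $H$. Apply Lemma \ref{lem:limit}(3), Theorem \ref{thm:key} and (C2).
\end{proof}

Let $H\subset\Gamma_\bs$ be finitely generated, with word length $\ell$. We call $H$ \emph{slow} if $\max\{\|\phi\|\mid\ell(\phi)\le n\}$ grows subexponentially in $n$. By \eqref{eq:count}, a slow group has subexponential word growth, so it is amenable.

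\begin{lem}\label{lem:enlarge}
Let $H\subset\Gamma_\bs$ be finitely generated, small and not slow. Suppose that it fixes a compatible set $K\subset\cL_\bs$ pointwise. Then a finite index subgroup of $H$ preserves a compatible set $K'\supset K$ with $\Span K'\ne\Span K$.
\end{lem}

\begin{proof}
Choose $\beta>0$ such that $\|\phi\|e^{-\beta\ell(\phi)}$ is unbounded on $H$. Let $\phi_n$ maximize this function among the elements with $\ell(\phi)\le n$. Then $\ell(\phi_n)$ and $r_n:=\|\phi_n\|$ tend to infinity. Let $(T,T^*)$ be the limit pair given by Lemma \ref{lem:limit}(3).

Write each $\phi_n$ as a shortest word and fix $j$. For $n$ in a set of the ultrafilter, the first $j$ letters give the same element $p_j$, and the last $j$ letters give the same element $q_j$. By maximality, $\|p_j^{-1}\phi_n\|$ and $\|\phi_nq_j^{-1}\|$ are at most $e^{-\beta j}r_n$. Using \eqref{eq:Lip}, we get
\[
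\|p_j^{-1}Tx\|\le e^{-\beta j}\|x\|,\qquad \|q_jT^*x\|\le c_0e^{-\beta j}\|x\|
\]
for all $x$ and $j$. Hence no nonzero point of $X:=T(\cL_\bs)\cup T^*(\cL_\bs)$ is fixed by $H$. On the other hand, $T$ and $T^*$ vanish on $K$, because $K$ is fixed and $r_n\to\infty$. So $\ii(X,K)=0$ by \eqref{eq:kernel}.

Take $H_0$ and $a\in X$ as in Theorem \ref{thm:key}. Then $K':=K\cup H_0a$ is compatible and $H_0$-invariant. Since $H$ does not fix $a$, Lemma \ref{lem:linear}(1) gives $a\notin\Span K$.
\end{proof}

\begin{thm}\label{thm:amenable}
For any mutation class $\bs$, every small subgroup of $\Gamma_\bs$ is amenable.
\end{thm}

\begin{proof}
We prove by descending induction on $m$ that a small subgroup $H$ is amenable if it fixes pointwise a compatible set $K$ with $\dim\Span K\ge m$. The case $m=0$, $K=\{0\}$ is the theorem, and for $m>2N$ there is nothing to prove.

Amenability is preserved by directed unions, so we may assume that $H$ is finitely generated. If $H$ is slow, it is amenable. Otherwise, Lemma \ref{lem:enlarge} gives a finite index subgroup $H_0$ preserving a compatible set $K'$ with $\dim\Span K'\ge m+1$. The kernel of the action of $H_0$ on $K'$ is amenable by induction. The image is virtually polycyclic by Lemma \ref{lem:linear}(2). Hence $H_0$ and $H$ are amenable.
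\end{proof}

\part{The Tits alternative}\label{part:Tits}

In this part, we assume that the theta functions of $\bs$ are Laurent polynomials. By Theorem \ref{thm:theta}, this holds when $\bs$ has a reddening sequence. We identify $\cX_\bs(\bR^\trop)$ with $\bR^N$ by the chart at $v_0$. Sums and spans refer to this chart.

\section{Intersection numbers of tropical points}\label{sec:theta}

In this section, we extend the intersection number to all tropical points.

\begin{prop}\label{prop:theta}
There is a pairing $\ii$ which makes $\cX_\bs(\bR^\trop)=\bR^N$ an intersection cone for $\Gamma_\bs$ and has the following properties.
\begin{enumerate}
\item $\ii(a+a',b)\le\ii(a,b)+\ii(a',b)$.
\item If $\ii(a,b)=0$, then $\|a+b\|=\|a\|+\|b\|$, and $\phi(a+b)=\phi a+\phi b$ for all $\phi\in\Gamma_\bs$.
\item For $w\in\bZ^N$, the function $\ii(w,\cdot)$ is the maximum of finitely many integral linear forms.
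\end{enumerate}
\end{prop}

\begin{proof}
For an integral point $w$, let $P_w^{(v)}$ be the Newton polytope of $F_w^{(v)}$ and $h_w^{(v)}$ its support function. For $w,w'\in\bZ^N$, put
\[
\ii(w,w'):=h_w^{(v)}(w')+h_{w'}^{(v)}(w)\in\bZ_{\ge0}.
\]
By Theorem \ref{thm:theta}(1), the proof of Lemma \ref{lem:F} applies. So $\ii$ does not depend on $v$, is $\Gamma_\bs$-invariant, and satisfies
\begin{equation}\label{eq:sign2}
-w_k^{(v)}\,w_k'^{(v)}\le\ii(w,w')\qquad\text{for all $v$ and $k$.}
\end{equation}
By Theorem \ref{thm:theta}(2) and (3), we have $P_{w+w'}\subset P_w+P_{w'}$ and $P_{mw}=mP_w$ for integers $m\ge1$. Hence $\ii$ is subadditive and homogeneous in each variable. Writing vectors as sums of the $\pm e_j$, we get $\ii(w,w')\le c\|w\|\|w'\|$ for a constant $c$, and then
\[
|\ii(w_1,w')-\ii(w_2,w')|\le c\|w_1-w_2\|\|w'\| .
\]
So $\ii$ extends by homogeneity to $\bQ^N$ and by continuity to $\bR^N$. Invariance, (1) and \eqref{eq:sign2} persist.

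By \eqref{eq:sign2}, $\ii(a,-a)>0$ for $a\ne0$, which gives (C1). Also by \eqref{eq:sign2}, two points with $\ii(a,b)=0$ have opposite signs in no coordinate of any chart. Together with \eqref{eq:gmut}, this gives (C2) and (2).

For (3), we follow \cite{Th}. The function $\varphi:=\ii(w,\cdot)$ is convex, homogeneous, Lipschitz and integer-valued on $\bZ^N$. Let $x$ be a point at which $\varphi$ is differentiable, and take $p_n\in\bZ^N$ with $p_n/n\to x$. By convexity, the integer $\varphi(p_n+e_j)-\varphi(p_n)$ lies between the $j$-th entries of subgradients at $p_n/n$ and at $(p_n+e_j)/n$. Both entries tend to $\partial_j\varphi(x)$, so $\nabla\varphi(x)\in\bZ^N$. The gradients are bounded, so only finitely many occur, and $\varphi$ is the maximum of the corresponding linear forms.
\end{proof}

\section{Small subgroups are virtually solvable}\label{sec:Tits}

In this section, we sharpen Lemma \ref{lem:enlarge} by replacing subexponential growth with polynomial growth. For this, we apply Theorem \ref{thm:key} to a cone built from the fixed points of the group.

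\subsection{Reduction along the fixed points}

\begin{lem}\label{lem:reduce}
Let $H\subset\Gamma_\bs$ be finitely generated and small. Suppose that it fixes a compatible set $K\subset\bR^N$ pointwise. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] A finite index subgroup of $H$ preserves a compatible set $K'\supset K$ with $\Span K'\ne\Span K$.
\item[(ii)] The word growth of $H$ is $O(n^{N^2})$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume that (i) fails. Each generator of $H$ is integral linear on the cones of a finite rational fan. So the fixed point set $\Fix H\subset\bR^N$ is a finite union of rational polyhedral cones. Let $\Phi\subset\Fix H$ be a finite set of integral points containing generators of each of these cones. Put
\[
Z:=\{a\in\bR^N\mid\ii(a,\Phi)=0\},\qquad Q:=\{q\in Z\mid\ii(q,Z)=0\}.
\]
Both sets are $H$-invariant. By Proposition \ref{prop:theta}(1) and (3), $Z$ is a rational polyhedral convex cone, $\ii(Z,\Fix H)=0$, and $Q$ is a closed convex cone. In particular, $Z\cap\Fix H\subset Q$, and $K\cup Q$ is an $H$-invariant compatible set. As (i) fails, $Q\subset\Span K$. So Lemma \ref{lem:linear}(1) gives
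\begin{equation}\label{eq:Q}
Q=Z\cap\Fix H .
\end{equation}
By Proposition \ref{prop:theta}(2), for $a\in Z$, $q\in Q$ and $\phi\in H$, we have
\begin{equation}\label{eq:split}
\phi(a+q)=\phi a+q,\qquad\|a+q\|=\|a\|+\|q\| .
\end{equation}

\emph{Step 1: the reduced cone.} Define
\[
\cL:=\{a\in Z\mid a-q\notin Z\text{ for all }q\in Q\setminus\{0\}\}.
\]
By \eqref{eq:split}, $\cL$ is $H$-invariant and $\cL\cap Q=\{0\}$. It is closed. Indeed, let $a\in Z$ and $a-q\in Z$ with $0\ne q\in Q$. Then $-q$ satisfies each defining inequality of $Z$ that is an equality at $a$. If $a'\in Z$ is close to $a$, no further inequality is an equality at $a'$. So $a'-\varepsilon q\in Z$ for small $\varepsilon>0$, and $a'\notin\cL$.

Next, we show that
\begin{equation}\label{eq:decomp}
Z=\cL+Q .
\end{equation}
For $z\in Z$, the set of $q\in Q$ with $z-q\in Z$ is compact by \eqref{eq:split}. If $q$ has the largest norm in this set, then $z-q\in\cL$, again by \eqref{eq:split}.

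Suppose that $a\in\cL$ and $\ii(a,\cL)=0$. Then $\ii(a,Z)=0$ by \eqref{eq:decomp} and subadditivity, so $a\in\cL\cap Q=\{0\}$. Thus $\cL$ is an intersection cone for $H$.

\emph{Step 2: the orbits of $H$ in $Z$ are bounded.}
Suppose that some orbit in $\cL$ is unbounded. Lemma \ref{lem:limit}(3) and Theorem \ref{thm:key}, applied to $\cL$, give a finite index subgroup $H_0$ and $0\ne a\in\cL$ such that $H_0a$ is compatible. Since $\ii(Z,K)=0$, the set $K\cup H_0a$ is compatible too. As (i) fails, $a\in\Span K$. Then $a\in\Fix H$ by Lemma \ref{lem:linear}(1), so $a\in Q$ by \eqref{eq:Q}. This contradicts $\cL\cap Q=\{0\}$. Hence the orbits in $\cL$ are bounded. By \eqref{eq:split} and \eqref{eq:decomp}, so are the orbits in $Z$.

\emph{Step 3: all orbits grow at most linearly.}
Let $\Phi'$ be a finite set of integral generators of $Z$. Their orbits are bounded and integral, hence finite. So a finite index subgroup $H_1\subset H$ fixes each point of $\Phi\cup\Phi'$. The function
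\[
\varphi:=\sum_{w\in\Phi\cup\Phi'}\ii(w,\cdot)
\]
is then $H_1$-invariant. It is the maximum of finitely many linear forms, and $\{\varphi\le0\}=Q$. By Hoffman's error bound for linear inequalities \cite{Hof}, the distance from any $x\in\bR^N$ to $Q$ is at most $c_1\varphi(x)$ for a constant $c_1$.

Fix a finite symmetric generating set of $H_1$, with word length $\ell$. Each generator $\sigma$ is Lipschitz and fixes $Q$ pointwise. Hence $\|\sigma x-x\|\le c_2\varphi(x)$ for a constant $c_2$ and all $x$. Since $\varphi$ is constant along orbits,
\[
\|\phi x-x\|\le c_2\,\varphi(x)\,\ell(\phi)\qquad(\phi\in H_1,\ x\in\bR^N).
\]
By Theorem \ref{thm:gF}(4), $\phi$ is determined by the integral vectors $\phi e_1,\dots,\phi e_N$. So $H_1$ has $O(n^{N^2})$ elements of length at most $n$, and (ii) holds.
\end{proof}

\subsection{Proof of the Tits alternative}
We use three known results.
\begin{enumerate}
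\item[(G1)] A finitely generated group with word growth $O(n^D)$ is virtually nilpotent \cite{Gro}. Its Hirsch length is at most $D$ by the Bass--Guivarc'h formula.
\item[(G2)] The Hirsch length extends to elementary amenable groups. It is additive in extensions, and it is the supremum of its values on finitely generated subgroups \cite{Hil}. An elementary amenable group of finite Hirsch length has a locally finite normal subgroup with virtually solvable quotient \cite{HL}.
\item[(G3)] For a variety over $\bQ$, the finite groups of birational automorphisms defined over $\bQ$ have bounded order (\cite[Theorem 1.4]{PS} together with \cite{Bir}).
\end{enumerate}

\begin{thm}\label{thm:Tits}
Assume that the theta functions of $\bs$ are Laurent polynomials. Then every small subgroup of $\Gamma_\bs$ is virtually solvable, of Hirsch length at most $(N+1)N^2$.
\end{thm}

\begin{proof}
We prove the following by descending induction on $m$. If a small subgroup $H$ fixes pointwise a compatible set $K\subset\bR^N$ with $\dim\Span K\ge m$, then $H$ is elementary amenable of Hirsch length at most $(N+1-m)N^2$. For $m=N+1$ there is nothing to prove.

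Let $m\le N$. By (G2), we may assume that $H$ is finitely generated, and we apply Lemma \ref{lem:reduce}. In case (ii), the claim follows from (G1). In case (i), a finite index subgroup $H_0$ acts on a compatible set $K'$ with $\dim\Span K'\ge m+1$. The image of this action is virtually polycyclic of Hirsch length at most $N^2$, by Lemma \ref{lem:linear}(2). The kernel is elementary amenable of Hirsch length at most $(N-m)N^2$, by induction. So the claim follows from (G2).

Now let $H$ be any small subgroup. By the case $m=0$ and (G2), it has a locally finite normal subgroup $\Lambda$ with $H/\Lambda$ virtually solvable. By Theorem \ref{thm:gF}(4), $\Gamma_\bs$ acts faithfully on the field $\bQ(A_1,\dots,A_N)$. So the finite subgroups of $\Lambda$ have bounded order by (G3), and $\Lambda$ is finite. The centralizer of $\Lambda$ has finite index in $H$ and is a central extension of a virtually solvable group. Hence $H$ is virtually solvable.
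\end{proof}

\appendix
\section{Cluster ensembles and theta functions}\label{sec:app}

In this section, we fix the conventions and state the quoted results on cluster algebras.

\subsection{Cluster modular group}
We follow \cite[Appendix A]{Kan}. The vertices $v$ of the labeled exchange graph $\Exch_\bs$ are the labeled seeds in $\bs$. Each has a skew-symmetric integral matrix $B^{(v)}=(b_{ij}^{(v)})$ of size $N$ and cluster variables $A_1^{(v)},\dots,A_N^{(v)}$. An edge is a mutation $\edge$ or a transposition of two labels. The group $\Gamma_\bs$ consists of the automorphisms of $\Exch_\bs$ that preserve the edge labels and the matrices $B^{(v)}$. It acts freely on the vertices, and acts on cluster variables by $\phi A_j^{(v)}=A_j^{(\phi v)}$.

A point of $\cX_\bs(\bR^\trop)$ is a family $w=(w^{(v)})_v$ of vectors in $\bR^N$. Its coordinates are permuted along transpositions, and for $\edge$ they satisfy
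\begin{equation}\label{eq:gmut}
w'_k=-w_k,\qquad w'_j=w_j+[\sgn(w_k)b_{jk}]_+w_k\quad(j\ne k).
\end{equation}
The action of $\Gamma_\bs$ is given by $(\phi w)^{(\phi v)}=w^{(v)}$. The rule \eqref{eq:gmut} is the max-plus tropicalization of
\[
y'_k=y_k^{-1},\qquad y'_j=y_j\,y_k^{[b_{kj}]_+}(1+y_k)^{-b_{kj}}\quad(j\ne k).
\]

\subsection{$g$-vectors and $F$-polynomials}
Let $g^{(v)}(u)$ and $F_u^{(v)}$ be the $g$-vector and the $F$-polynomial of a cluster variable $u$, defined as in \cite{FZ} with the initial matrix $B^{(v)}$. Thus $u=A^gF(\hat y)$, where $\hat y_j=\prod_iA_i^{b_{ij}}$.

\begin{thm}[\cite{FZ,DWZ,LS,Nak}]\label{thm:gF}
\begin{enumerate}
\item $F_u^{(v)}$ has nonnegative coefficients and constant term $1$. One of its monomials, $y^{f^{(v)}(u)}$, is divisible by all the others.
\item The family $g(u)=(g^{(v)}(u))_v$ is an integral point of $\cX_\bs(\bR^\trop)$, and for $\edge$ we have
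\begin{equation}\label{eq:Fmut}
F'(y')=F(y)\,(1+y_k^{-1})^{[g_k]_+}(1+y_k)^{-[-g_k]_+}.
\end{equation}
\item Negating all exchange matrices does not change the cluster variables. It replaces $g$ by $g+Bf$, and $F(y)$ by $y^fF(y^{-1})$.
\item A vertex $v$ is determined by the tuple $(A_j^{(v)})_j$, and also by the tuple $(g^{(v_0)}(A_j^{(v)}))_j$.
\end{enumerate}
\end{thm}

Here (1) and (2) are proved in \cite{DWZ}, with positivity from \cite{LS}. Item (3) follows from \cite[Proposition 5.3]{FZ}, and (4) is the synchronicity theorem of \cite{Nak}.

\subsection{Theta functions}
For an integral point $w\in\cX_\bs(\bR^\trop)$ and a vertex $v$, the theta function of \cite{GHKK} with principal coefficients at $v$ has the form $A^{w^{(v)}}F_w^{(v)}(\hat y)$. Here $F_w^{(v)}$ is a power series with nonnegative integral coefficients and constant term $1$, which depends only on $B^{(v)}$ and $w^{(v)}$. It is the $F$-polynomial of a cluster monomial when $w$ is its $g$-vector. We say that \emph{the theta functions are Laurent polynomials} if every $F_w^{(v)}$ is a polynomial. A \emph{reddening sequence} is a path from $v_0$ to a vertex whose cluster variables have the $g$-vectors $-e_1,\dots,-e_N$ at $v_0$.

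\begin{thm}[\cite{GHKK}; see also {\cite[Appendix A]{Qin}}]\label{thm:theta}
\begin{enumerate}
\item If $F_w^{(v)}$ is a polynomial for one $v$, then it is so for all $v$, and \eqref{eq:Fmut} holds with $g=w$.
\item At any vertex, $F_wF_{w'}-F_{w+w'}$ has nonnegative coefficients.
\item If $y^n$ occurs in $F_w$, then $y^{mn}$ occurs in $F_{mw}$ for all $m\ge1$.
\item If $\bs$ has a reddening sequence, then the theta functions are Laurent polynomials.
\end{enumerate}
\end{thm}

Item (1) is the mutation invariance of theta functions \cite[Propositions 3.6 and 7.1]{GHKK}. Item (2) is the positivity of their structure constants \cite[Proposition 6.4]{GHKK}. Item (3) holds because wall functions have nonnegative coefficients \cite[Theorem 1.13]{GHKK}, so that multiplying all exponents of a broken line by $m$ gives a broken line. Item (4) follows from (1) and (2), since every integral vector is a sum of vectors $\pm e_j$.

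\begin{thebibliography}{GHKK18}

\bibitem[AMS95]{AMS} H. Abels, G. A. Margulis and G. A. Soifer, \emph{Semigroups containing proximal linear maps}, Israel J. Math. \textbf{91} (1995).

\bibitem[Bir21]{Bir} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).

\bibitem[BLM83]{BLM} J. Birman, A. Lubotzky and J. McCarthy, \emph{Abelian and solvable subgroups of the mapping class groups}, Duke Math. J. \textbf{50} (1983).

\bibitem[Can11]{Can} S. Cantat, \emph{Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. \textbf{174} (2011).

\bibitem[Cao23]{Cao} P. Cao, \emph{F-invariant in cluster algebras}, arXiv:2306.11438.

\bibitem[DK20]{DK} L. Demonet and B. Keller, \emph{A survey on maximal green sequences}, Contemp. Math. \textbf{758} (2020).

\bibitem[DWZ10]{DWZ} H. Derksen, J. Weyman and A. Zelevinsky, \emph{Quivers with potentials and their representations II: applications to cluster algebras}, J. Amer. Math. Soc. \textbf{23} (2010).

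\bibitem[FG09]{FG} V. V. Fock and A. B. Goncharov, \emph{Cluster ensembles, quantization and the dilogarithm}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem[FZ07]{FZ} S. Fomin and A. Zelevinsky, \emph{Cluster algebras IV: coefficients}, Compos. Math. \textbf{143} (2007).

\bibitem[FuG19]{FuGy} S. Fujiwara and Y. Gyoda, \emph{Duality between final-seed and initial-seed mutations in cluster algebras}, SIGMA \textbf{15} (2019).

\bibitem[GS18]{GS} A. B. Goncharov and L. Shen, \emph{Donaldson--Thomas transformations of moduli spaces of $G$-local systems}, Adv. Math. \textbf{327} (2018).

\bibitem[Gro81]{Gro} M. Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES \textbf{53} (1981).

\bibitem[GHKK18]{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem[Hil91]{Hil} J. A. Hillman, \emph{Elementary amenable groups and 4-manifolds with Euler characteristic 0}, J. Austral. Math. Soc. Ser. A \textbf{50} (1991).

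\bibitem[HL92]{HL} J. A. Hillman and P. A. Linnell, \emph{Elementary amenable groups of finite Hirsch length are locally-finite by virtually-solvable}, J. Austral. Math. Soc. Ser. A \textbf{52} (1992).

\bibitem[Hof52]{Hof} A. J. Hoffman, \emph{On approximate solutions of systems of linear inequalities}, J. Research Nat. Bur. Standards \textbf{49} (1952).

\bibitem[Ish19]{Ish19} T. Ishibashi, \emph{On a Nielsen--Thurston classification theory for cluster modular groups}, Ann. Inst. Fourier \textbf{69} (2019).

\bibitem[Ish26]{Ish26} T. Ishibashi, \emph{Fixed point theorem for cluster modular groups}, arXiv:2603.14338.

\bibitem[IK21]{IK} T. Ishibashi and S. Kano, \emph{Algebraic entropy of sign-stable mutation loops}, Geom. Dedicata \textbf{214} (2021).

\bibitem[Iva92]{Iva} N. V. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. \textbf{115}, Amer. Math. Soc., 1992.

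\bibitem[Kan23]{Kan} S. Kano, \emph{Train track combinatorics and cluster algebras}, arXiv preprint (2023).

\bibitem[LS15]{LS} K. Lee and R. Schiffler, \emph{Positivity for cluster algebras}, Ann. of Math. \textbf{182} (2015).

\bibitem[McC85]{McC} J. McCarthy, \emph{A ``Tits-alternative'' for subgroups of surface mapping class groups}, Trans. Amer. Math. Soc. \textbf{291} (1985).

\bibitem[Nak21]{Nak} T. Nakanishi, \emph{Synchronicity phenomenon in cluster patterns}, J. Lond. Math. Soc. \textbf{103} (2021).

\bibitem[PS14]{PS} Yu. Prokhorov and C. Shramov, \emph{Jordan property for groups of birational selfmaps}, Compos. Math. \textbf{150} (2014).

\bibitem[Qin24]{Qin} F. Qin, \emph{Bases for upper cluster algebras and tropical points}, J. Eur. Math. Soc. \textbf{26} (2024).

\bibitem[Seg83]{Seg} D. Segal, \emph{Polycyclic groups}, Cambridge Tracts in Math. \textbf{82}, Cambridge Univ. Press, 1983.

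\bibitem[SW21]{SW} L. Shen and D. Weng, \emph{Cluster structures on double Bott--Samelson cells}, Forum Math. Sigma \textbf{9} (2021).

\bibitem[Thu86]{Th} W. P. Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. \textbf{59} (1986), no. 339.

\bibitem[Tit72]{Tits} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra \textbf{20} (1972).

\bibitem[Ure21]{Ure} C. Urech, \emph{Subgroups of elliptic elements of the Cremona group}, J. Reine Angew. Math. \textbf{770} (2021).

\bibitem[Yur19]{Yur} T. Yurikusa, \emph{Combinatorial cluster expansion formulas from triangulated surfaces}, Electron. J. Combin. \textbf{26} (2019).

\end{thebibliography}

\end{document}
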